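\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{int}

\title{Whitney cubes, the Whitney trick, and extensions of bi-Lipschitz maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dimensions $d$ and $n$ for which every bi-Lipschitz map from a subset of $\R^d$ to $\R^n$ extends to a bi-Lipschitz embedding of $\R^d$ in $\R^n$. They are those with $n\geq 2d$ and $(d,n)\neq(2,4)$. David and Semmes treated $n\geq 2d+1$, MacManus treated $(d,n)=(1,2)$, and linking numbers rule out $n<2d$. We settle the remaining cases $n=2d\geq4$. For $d\geq3$, the extension exists, with a constant depending only on $d$ and the constant of the given map. The main tool is a Whitney trick performed uniformly at all locations and scales. For $d=2$, a wild disk prevents even a topological extension.
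\end{abstract}

\maketitle

\section{Introduction}

We consider the extension problem for bi-Lipschitz maps between Euclidean spaces. A map $f:A\to\R^n$ defined on a set $A\subset\R^d$ is \textbf{$L$-bi-Lipschitz} if
\[
L^{-1}|x-y|\leq |f(x)-f(y)|\leq L|x-y| \qquad\text{for all } x,y\in A.
\]
By Kirszbraun's theorem, $f$ has an extension to $\R^d$ that satisfies the upper bound. An extension that also satisfies a lower bound is an embedding, so its existence is partly a topological question. We say that $(d,n)$ has the \textbf{extension property} if for every $L$ there is an $L'$ such that every $L$-bi-Lipschitz map from a subset of $\R^d$ to $\R^n$ extends to an $L'$-bi-Lipschitz map $\R^d\to\R^n$.

The critical target dimension is $n=2d$. Above it, a generic extension has no double points, and below it, there are linking obstructions. At $n=2d$, a generic extension has isolated double points. There may be infinitely many, accumulating on $f(A)$, and they must be removed with bounds that do not deteriorate with the scale. Our results divide as follows:
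\begin{itemize}
\item Theorem \ref{T:A} establishes the extension property for $n=2d$ and all $d\geq3$.
\item Theorem \ref{T:B} shows that it fails for $(d,n)=(2,4)$.
\item Theorem \ref{T:C} combines these with earlier work to decide every pair $(d,n)$.
\end{itemize}

\subsection{Earlier related results}
David and Semmes \cite[Section 17]{DS} proved that if $n\geq2d+1$, then every $L$-bi-Lipschitz map from a compact subset of $\R^d$ to $\R^n$ has a $C(L,d,n)$-bi-Lipschitz extension $\R^d\to\R^n$. They used this in their characterizations of uniformly rectifiable sets. MacManus \cite{Mac} proved that every $L$-bi-Lipschitz map from a subset of a line to the plane extends to a $C(L)$-bi-Lipschitz homeomorphism of the plane. This generalized theorems of Tukia \cite{Tu} and of Jerison and Kenig \cite{JK}, and it gives the extension property for $(1,2)$. To our knowledge, no other case with $n=2d$ had been decided.

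Later work has varied the problem in other directions. Azzam and Schul \cite{AS} obtained extensions in every codimension after restricting the map to large pieces of its domain. Mahabadi, Makarychev, Makarychev, and Razenshteyn \cite{MMMR} obtained extensions with linear distortion bounds after enlarging the target to $\R^{n+d}$. Honeycutt, Vellis, and Zimmerman \cite{HVZ} generalized the case $d=1$ of the David--Semmes theorem to metric space targets. Dymond and Kalu\v{z}a \cite{DK} solved the problem for separated nets when $d=n=2$.

\subsection{Main results and organization}
Our first result lowers the David--Semmes bound to $2d$. It is proven as Theorem \ref{T:Extension}.

\begin{mainthm}\label{T:A}
For every $d\geq3$ and $L\geq1$, there is an $L'=L'(d,L)$ such that every $L$-bi-Lipschitz map from a subset of $\R^d$ to $\R^{2d}$ extends to an $L'$-bi-Lipschitz map $\R^d\to\R^{2d}$.
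\end{mainthm}

The proof extends $f$ over the Whitney cubes of $\R^d-A$. Its starting point is that a proper closed subset of $\R^d$ carries no $d$-dimensional cohomology, so that $\R^{2d}-f(A)$ is $(d-1)$-connected. This lets us map each cube to a singular disk that stays far from $f(A)$. Two of these disks may have nonzero intersection number. The two cubes may also be separated by $A$, so that one cannot push a double point along a path from one cube to the other. We instead cancel each intersection number with a $d$-sphere, supplied by Alexander duality, which links the boundaries of those two disks and of no others. The Whitney trick then removes the double points. We use compactness, and we obtain no explicit bound for $L'$.

Several of the techniques are classical. Intersection numbers of top-dimensional cells as obstructions to embedding go back to van Kampen \cite{vK}. We use the Whitney trick \cite{Wh} together with the method of Penrose, Whitehead, and Zeeman \cite{PWZ} and Irwin \cite{Ir} for enclosing singularities in balls. We get uniform constants by arranging that only finitely many local configurations occur, an idea of Carleson \cite{Ca} developed by Tukia and V\"ais\"al\"a \cite{TV}.

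The hypothesis $d\geq3$ cannot be dropped. The next result is Theorem \ref{T:Wild} below.

\begin{mainthm}\label{T:B}
There is a set $A\subset\R^2$, the disjoint union of a closed disk and a circle, and a bi-Lipschitz map $f:A\to\R^4$ that has no continuous injective extension $\R^2\to\R^4$.
\end{mainthm}

The example is built from the wild arc of Fox and Artin \cite{FA}. It is well known that their constructions have bi-Lipschitz versions; see Gehring \cite{Ge} and Luukkainen and V\"ais\"al\"a \cite{LV}.

The resulting classification, restated as Theorem \ref{T:Classification}, shows that the metric problem and the topological problem are solvable in the same dimensions.

\begin{mainthm}\label{T:C}
For positive integers $d$ and $n$, the following are equivalent:
\begin{itemize}
\item[(a)] The pair $(d,n)$ has the extension property.
\item[(b)] Every bi-Lipschitz map from a compact subset of $\R^d$ to $\R^n$ has a continuous injective extension $\R^d\to\R^n$.
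\item[(c)] $n\geq2d$ and $(d,n)\neq(2,4)$.
\end{itemize}
\end{mainthm}

Section \ref{S:Definitions} introduces a cell structure on $\R^d-A$ and the classes of maps that we use on it. Section \ref{S:Complements} gives uniform connectivity and duality statements for complements of bi-Lipschitz images. Theorem \ref{T:A} is proven in Section \ref{S:Extension}. Section \ref{S:Classification} contains Theorems \ref{T:B} and \ref{T:C}, applications to quasi-isometric embeddings and uniform rectifiability, and some questions.

\section{Key definitions}\label{S:Definitions}

Section \ref{S:Cells} defines the cells over which we extend. Sections \ref{S:Control} and \ref{S:Generic} define three properties of maps on these cells: control, finite type, and genericity.

Through Section \ref{S:Extension}, we fix $d\geq3$ and $L\geq1$. We let $A$ be a nonempty, proper, closed subset of $\R^d$ and $f:A\to\R^{2d}$ an $L$-bi-Lipschitz map. Put $U:=\R^d-A$ and $\rho(x):=\dist(x,A)$. Our constructions are made for all pairs $(A,f)$ at once. A \textbf{constant} is a number, and a \textbf{fixed finite set} is a finite set, that depends on $d$, $L$, and previously chosen constants and fixed finite sets, but not on $(A,f)$. All cubes are closed and parallel to the axes. We abbreviate ``piecewise linear'' to PL and use \cite{RS} as our reference for PL topology.

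\subsection{The Whitney complex}\label{S:Cells}

Choose a Whitney decomposition of $U$ \cite[Chapter VI]{St}. This is a locally finite cover of $U$ by dyadic cubes $Q$ with disjoint interiors such that
\[
\diam Q\leq\dist(Q,A)\leq4\diam Q.
\]

\begin{definition}
For $x\in U$, let $\ell(x)$ be the least side length of a Whitney cube containing $x$. Let $\sigma(x)$ be the closed face of the dyadic grid of mesh $\ell(x)$ whose relative interior contains $x$. The sets $\sigma=\sigma(x)$ are the \textbf{cells}, and $\ell_\sigma:=\ell(x)$ is the \textbf{scale} of $\sigma$.
\end{definition}

\begin{lemma}
The scale is well defined, the relative interiors of the cells partition $U$, and the boundary of each cell is a finite union of cells of lower dimension. The $d$-cells are the Whitney cubes.
\end{lemma}

\begin{proof}
Since $\sigma(x)$ is a face of a Whitney cube of side $\ell(x)$, we have $\ell\leq\ell(x)$ on $\sigma(x)$. Suppose that a smaller Whitney cube meets its relative interior. The dyadic ancestor $P$ of that cube with side $\ell(x)$ then contains $\sigma(x)$. Every Whitney cube meeting $\Int P$ is strictly contained in $P$, and by local finiteness one of them contains $x$. This contradicts the definition of $\ell(x)$. So $\ell$ is constant on the relative interior of $\sigma(x)$, which proves the first two claims.

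If $y\in\partial\sigma(x)$, then $\ell(y)\leq\ell(x)$, so $\sigma(y)$ lies in a proper face of $\sigma(x)$. Local finiteness gives the third claim, and the last is immediate.
\end{proof}

A \textbf{subcomplex} is a union of cells, and $U^{(j)}$ is the union of the cells of dimension at most $j$. For each cell $\sigma$, choose a point $a_\sigma\in A$ nearest to $\sigma$. With $c:=6\sqrt d$, we have
\begin{equation}\label{Eq:Whitney}
\ell_\sigma\leq\rho(x)\leq|x-a_\sigma|\leq c\,\ell_\sigma\qquad\text{for all }x\in\sigma.
\end{equation}

\subsection{Controlled maps and maps of finite type}\label{S:Control}

The image of a cell will be confined to the following region.

\begin{definition}
For $t\geq1$, put
\[
V_t(\sigma):=\{z\in\R^{2d}:\ |z-f(a_\sigma)|<t\ell_\sigma,\ \ \dist(z,f(A))>\ell_\sigma/t\}.
\]
Two cells $\sigma$ and $\tau$ are \textbf{$M$-close} if $M^{-1}\leq\ell_\tau/\ell_\sigma\leq M$ and $\dist(\sigma,\tau)\leq M\min(\ell_\sigma,\ell_\tau)$.
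\end{definition}

We rescale the source and target near $\sigma$ by the similarities
\[
\alpha_\sigma(x):=x/\ell_\sigma-v_\sigma,\qquad\qquad\beta_\sigma(z):=z/\ell_\sigma-w_\sigma.
\]
Here $v_\sigma\in\Z^d$ is chosen so that $\alpha_\sigma(\sigma)$ is a face of $[0,1]^d$, and $w_\sigma\in\Z^{2d}$ is chosen so that $\beta_\sigma(f(a_\sigma))\in[0,1]^{2d}$.

\begin{lemma}\label{L:Close}
Let $t,M\geq1$ be constants.
\begin{itemize}
\item[(a)] There is a constant $M'$ such that $\sigma$ and $\tau$ are $M'$-close whenever $\sigma\cap\tau\neq\varnothing$ or $V_t(\sigma)\cap V_t(\tau)\neq\varnothing$.
\item[(b)] There is a constant $t'$ such that $V_t(\tau)\subset V_{t'}(\sigma)$ whenever $\sigma$ and $\tau$ are $M$-close.
\item[(c)] For $M$-close cells, the maps $\alpha_\sigma\alpha_\tau^{-1}$ and $\beta_\sigma\beta_\tau^{-1}$ lie in a fixed finite set. The number of cells $M$-close to a given cell is bounded by a constant.
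\end{itemize}
\end{lemma}

\begin{proof}
Cells that meet are $c$-close by \eqref{Eq:Whitney}. If $z\in V_t(\sigma)\cap V_t(\tau)$, then $\ell_\sigma/t<\dist(z,f(A))<t\ell_\tau$, and likewise with $\sigma$ and $\tau$ exchanged. Also $|a_\sigma-a_\tau|\leq Lt(\ell_\sigma+\ell_\tau)$. Together with \eqref{Eq:Whitney}, this gives (a).

For $M$-close cells, \eqref{Eq:Whitney} gives $|f(a_\sigma)-f(a_\tau)|\leq L(c+M+cM)\ell_\sigma$, and (b) follows. In (c), both maps have ratio $\ell_\tau/\ell_\sigma$, a power of $2$ between $M^{-1}$ and $M$. Their translation parts are bounded by a constant and have coordinates in $2^{-k}\Z$, where $2^k\geq M$. Finally, given $\sigma$, the cell $\tau$ is determined by $\alpha_\sigma\alpha_\tau^{-1}$ and a face of $[0,1]^d$.
\end{proof}

\begin{definition}
Let $K$ be a subcomplex and $g:K\to\R^{2d}$ a PL map. We call $g$ \textbf{$t$-controlled} if $g(\sigma)\subset V_t(\sigma)$ for every cell $\sigma\subset K$. We say that $g$ has \textbf{finite type} if the maps $\beta_\sigma\circ g\circ\alpha_\sigma^{-1}:\alpha_\sigma(\sigma)\to\R^{2d}$, for $\sigma\subset K$, all belong to a fixed finite set of PL maps.
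\end{definition}

These two properties convert injectivity into a metric estimate.

\begin{lemma}\label{L:Criterion}
Let $t$ be a constant. If $g:K\to\R^{2d}$ is injective, $t$-controlled, and of finite type, then there is a constant $\Lambda$ such that $F:=f\cup g:A\cup K\to\R^{2d}$ is $\Lambda$-bi-Lipschitz.
\end{lemma}

\begin{proof}
Let $x\in\sigma\subset K$ and $y\in\tau\subset K$, with $\ell:=\ell_\sigma\geq\ell_\tau$. We also allow $y\in A$, in which case we put $\ell_\tau:=0$ and $a_\tau:=y$. Comparing with $a_\sigma$ and $a_\tau$ gives
\begin{equation}\label{Eq:Coarse}
L^{-1}(|x-y|-2c\ell)-2t\ell\ \leq\ |F(x)-F(y)|\ \leq\ L(|x-y|+2c\ell)+2t\ell.
\end{equation}
Put $M_1:=4c+4tL$ and $M_2:=\max(2c,2t^2)$. If $|x-y|\geq M_1\ell$, then by \eqref{Eq:Coarse} the ratio $|F(x)-F(y)|/|x-y|$ lies between $1/(2L)$ and $2L$.

Suppose next that $|x-y|<M_1\ell$ and $\ell_\tau\leq\ell/M_2$. Comparing distances to $A$ and to $f(A)$ gives
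\[
|x-y|\geq\ell-c\ell_\tau\geq\ell/2,\qquad\qquad|F(x)-F(y)|\geq\ell/t-t\ell_\tau\geq\ell/(2t).
\]
With \eqref{Eq:Coarse}, this shows that both distances are comparable to $\ell$.

In the remaining case, $\sigma$ and $\tau$ are $M_1M_2$-close. By Lemma \ref{L:Close} (c), the restriction of $\beta_\sigma g\alpha_\sigma^{-1}$ to $\alpha_\sigma(\sigma\cup\tau)$ lies in a fixed finite set of PL embeddings of compact polyhedra. Each of these is bi-Lipschitz, and $\alpha_\sigma$ and $\beta_\sigma$ have the same ratio.
\end{proof}

\subsection{Generic maps and intersection numbers}\label{S:Generic}

A point $x$ is \textbf{singular} for a map $g$ if $g(x)=g(y)$ for some $y\neq x$, and then $y$ is a \textbf{partner} of $x$.

\begin{definition}
A PL map $g:X\to\R^{2d}$ on a compact polyhedron $X\subset U$ is \textbf{generic} if the following hold:
\begin{itemize}
\item It has finitely many singular points. They lie in the interior of $X$ in $\R^d$ and not in $U^{(d-1)}$.
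\item Each singular point $x$ has exactly one partner $y$. The map $g$ is affine near $x$ and near $y$, and the two sheets are transverse.
\end{itemize}
A map on an infinite subcomplex is generic if its restriction to each finite subcomplex is. For distinct Whitney cubes $Q$ and $R$ in the domain of a generic map, the \textbf{intersection number} $I(Q,R)$ is the sum of the intersection signs over the pairs of partners $(x,y)\in Q\times R$.
\end{definition}

Thus $I(Q,R)=\pm I(R,Q)$, and a generic map is injective on $U^{(d-1)}$.

\section{Complements of bi-Lipschitz images}\label{S:Complements}

Section \ref{S:Single} describes the complement of a single bi-Lipschitz image. In Section \ref{S:Uniform}, we make this description uniform and apply it to the regions $V_t(\sigma)$. We write $\lk$ for the linking number of a $d$-cycle with a disjoint $(d-1)$-cycle in $\R^{2d}$.

\subsection{Connectivity and duality}\label{S:Single}

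\begin{lemma}\label{L:Duality}
Let $E$ be a proper closed subset of $\R^d$, let $h:E\to\R^{2d}$ be bi-Lipschitz, and put $\Omega:=\R^{2d}-h(E)$.
\begin{itemize}
\item[(a)] The space $\Omega$ is $(d-1)$-connected.
\item[(b)] For any $x,y\in\R^d-E$, there is a map $\Sigma:S^d\to\Omega$ such that for every $d$-cube $P$ with $\partial P\subset E$,
\begin{equation}\label{Eq:Linking}
|\lk(\Sigma,h|_{\partial P})|=\begin{cases}1&\text{if $P$ contains exactly one of $x$ and $y$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
The map $h$ extends to an embedding of $\widehat E:=E\cup\{\infty\}\subset S^d$ in $S^{2d}$. Alexander duality in $S^{2d}$ and in $S^d$, with reduced \v{C}ech cohomology, gives
\begin{equation}\label{Eq:Duality}
\widetilde H_i(\Omega)\cong\check H^{2d-1-i}(\widehat E)\cong\widetilde H_{i-d}(\R^d-E).
\end{equation}
Since $\R^d-E$ is nonempty, these groups vanish for $i\leq d-1$.

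Let $\gamma$ be a polygonal loop in $\Omega$. The cone on $\gamma$ with apex $z$ meets $h(E)$ only if
\[
z=\gamma(\theta)+r(h(e)-\gamma(\theta))\qquad\text{for some }\theta\in S^1,\ e\in E,\ r\geq1.
\]
These points form a locally Lipschitz image of a subset of $S^1\times\R^d\times\R$. They have measure zero because $d+2<2d$. Hence $\Omega$ is simply connected, and (a) follows from the Hurewicz theorem.

That theorem also shows that the class in $H_d(\Omega)$ corresponding to $[y]-[x]$ under \eqref{Eq:Duality} is represented by a map $\Sigma:S^d\to\Omega$. The isomorphisms \eqref{Eq:Duality} are natural under passage to closed subsets of $E$. So the class of $\Sigma$ in
\[
H_d(\R^{2d}-h(\partial P))\cong\widetilde H_0(\R^d-\partial P)\cong\Z
\]
is again $[y]-[x]$. Up to sign, this integer is the linking number, which proves (b).
\end{proof}

\subsection{Uniform versions}\label{S:Uniform}

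For a bi-Lipschitz map $h:E\to\R^{2d}$, put
\[
W_t(h):=\{z\in\R^{2d}:\ |z|<t,\ \ \dist(z,h(E))>1/t\}.
\]

\begin{proposition}\label{P:Uniform}
For all $\Lambda,t\geq1$, there is a $T=T(d,\Lambda,t)\geq t$ with the following property. Let $E\subset\R^d$ be a closed set containing $0$, and let $h:E\to\R^{2d}$ be $\Lambda$-bi-Lipschitz with $h(0)=0$. Let $x,y\in\R^d$ have norm at most $t$ and distance at least $1/t$ from $E$. Then:
\begin{itemize}
\item[(a)] The set $W_T(h)$ is nonempty, and every map $S^i\to W_t(h)$ with $0\leq i\leq d-1$ is null-homotopic in $W_T(h)$.
\item[(b)] There is a map $\Sigma:S^d\to W_T(h)$ that satisfies \eqref{Eq:Linking} for every $d$-cube $P$ with $\partial P\subset E$ and $\diam P\leq\dist(P,0)$.
\end{itemize}
\end{proposition}

\begin{proof}
Otherwise, for each integer $k\geq t$ there are data $(E_k,h_k,x_k,y_k)$ for which the conclusion fails with $T=k$. Extend each $h_k$ to a $\Lambda$-Lipschitz map on $\R^d$. After passing to a subsequence, $h_k\to h$ locally uniformly, $E_k\to E$ locally in the Hausdorff sense, $x_k\to x$, and $y_k\to y$. Then $h|_E$ is $\Lambda$-bi-Lipschitz and $x,y\notin E$.

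Since $|h_k(e)|\geq|e|/\Lambda$ on $E_k$, the functions $\dist(\cdot,h_k(E_k))$ converge locally uniformly to $\dist(\cdot,h(E))$. Hence every compact subset of $\Omega:=\R^{2d}-h(E)$ lies in $W_k(h_k)$ for all large $k$. We show that (a) and (b) both hold for large $k$, which is a contradiction.

For large $k$, all the sets $W_t(h_k)$ lie in one nonempty compact polyhedron $C\subset\Omega$. A map $S^i\to C$ with $i\leq d-1$ can be deformed within $C$ into the $(d-1)$-skeleton of $C$. By Lemma \ref{L:Duality} (a), that skeleton contracts in a compact subset of $\Omega$. This gives (a).

For (b), take the map $\Sigma$ given by Lemma \ref{L:Duality} (b). It has values in $W_k(h_k)$ for large $k$. Suppose that for infinitely many $k$, some cube $P_k$ as in (b) violates \eqref{Eq:Linking} for $h_k$, $x_k$, and $y_k$. Because $\diam P_k\leq\dist(P_k,0)$, a subsequence falls into one of three cases.
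\begin{itemize}
\item If $\dist(P_k,0)\to\infty$, then $h_k(\partial P_k)$ eventually misses a ball containing the image of $\Sigma$. The linking number is then zero, and $x_k,y_k\notin P_k$.
\item If $P_k$ converges to a point, then that point lies in $E$. So $h_k(\partial P_k)$ eventually lies in a ball missing the image of $\Sigma$. Again the linking number is zero, and $x_k,y_k\notin P_k$.
\item If $P_k$ converges to a $d$-cube $P$, then $\partial P\subset E$, and $h_k|_{\partial P_k}$ converges uniformly to $h|_{\partial P}$ after affine reparametrization. As $x,y\notin\partial P$, both sides of \eqref{Eq:Linking} eventually agree with their values for $h$, $P$, $x$, and $y$.
\end{itemize}
In each case \eqref{Eq:Linking} holds for large $k$, contrary to the choice of $P_k$.
\end{proof}

\begin{corollary}\label{C:Regions}
Let $t$ and $M$ be constants.
\begin{itemize}
\item[(a)] There is a constant $T\geq t$ such that for every cell $\sigma$, the set $V_T(\sigma)$ is nonempty and every map $S^i\to V_t(\sigma)$ with $0\leq i\leq d-1$ is null-homotopic in $V_T(\sigma)$.
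\item[(b)] Let $g:U^{(d-1)}\to\R^{2d}$ be injective, $t$-controlled, and of finite type. There is a constant $T$ such that for all distinct $M$-close Whitney cubes $Q$ and $R$, there is a map
\[
\Sigma_{Q,R}:S^d\to V_T(Q)-g(U^{(d-1)})
\]
with $\lk(\Sigma_{Q,R},g|_{\partial R})=\pm1$ and $\lk(\Sigma_{Q,R},g|_{\partial P})=0$ for every Whitney cube $P\neq Q,R$.
\end{itemize}
\end{corollary}

\begin{proof}
For (a), translate $a_\sigma$ and $f(a_\sigma)$ to the origins and divide both spaces by $\ell_\sigma$. By \eqref{Eq:Whitney}, Proposition \ref{P:Uniform} (a) applies to the rescaled map $f$, with $x=y$ a point of $\sigma$ and with $\max(t,c)$ in place of $t$.

For (b), the map $f\cup g$ on the closed set $A\cup U^{(d-1)}$ is $\Lambda$-bi-Lipschitz for a constant $\Lambda$, by Lemma \ref{L:Criterion}. Rescale it in the same way at $Q$, and apply Proposition \ref{P:Uniform} (b) with $x$ and $y$ the centers of $Q$ and $R$. After rescaling, these points have bounded norm and distance at least $1/(2M)$ from the domain. Every Whitney cube $P$ is covered by the conclusion, since $\diam P\leq\dist(P,A)\leq\dist(P,a_Q)$.
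\end{proof}

\section{Extension in dimension $2d$}\label{S:Extension}

Section \ref{S:PL} contains two lemmas that modify a map on one cell, with no metric bounds. Section \ref{S:Rounds} shows how to make such modifications on all cells while preserving finite type. We prove Theorem \ref{T:A} in Section \ref{S:Proof}.

\subsection{Lemmas on piecewise linear maps}\label{S:PL}

The first lemma is a standard form of general position.

\begin{lemma}\label{L:GP}
Let $X\subset U$ be a compact polyhedron. Let $B$ be a cell, or a $d$-cube inside a Whitney cube, with $B\cap X=\partial B$. If $u:X\cup B\to\R^{2d}$ is continuous and $u|_X$ is generic, then $u$ can be uniformly approximated by generic maps that agree with it on $X$.
\end{lemma}

\begin{proof}
Triangulate $X\cup B$ finely, compatibly with $B$ and $U^{(d-1)}$, so that $X$ is a full subcomplex on whose simplices $u$ is affine. Call the vertices outside $X$ free. Let $u_w$ be the simplexwise affine map that agrees with $u$ on $X$ and has the list $w$ of values at the free vertices.

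Let $p\notin X$ and $p'\neq p$. If the barycentric coordinates of $p$ and $p'$ differ at some free vertex, then $w\mapsto u_w(p)-u_w(p')$ is a submersion. If they agree at all free vertices, then $u_w(p)-u_w(p')$ is a positive multiple of $u(q)-u(q')$ for distinct $q,q'\in\partial B$. This is nonzero, since $\partial B$ contains no singular point of $u|_X$.

By Sard's theorem, for almost every $w$, zero is therefore a regular value of $(p,p')\mapsto u_w(p)-u_w(p')$ on each product of two open simplices not both in $X$, with the diagonal removed. So a coincidence occurs only between two open $d$-simplices, and it is then unique and transverse. Choose such a $w$ near the values of $u$. If three or more sheets pass through a point, then at most two come from $X$. We translate the others by small generic vectors near that point, which leaves only transverse double points.
\end{proof}

For the second lemma, we use the following form of the Whitney trick \cite[Theorem 5.12]{RS}. Suppose that two connected, oriented, locally flat PL submanifolds, of complementary dimensions both at least $3$, meet transversally in a simply connected PL manifold. Then any two intersection points of opposite signs can be removed by moving one submanifold through a compactly supported ambient isotopy, without changing the other intersections. Local flatness is automatic in codimension at least $3$ \cite{Ze}.

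\begin{lemma}\label{L:Trick}
Let $g$ be a generic map on a finite subcomplex $K$. Let $Q\subset K$ be a Whitney cube with $I(Q,R)=0$ for all other Whitney cubes $R\subset K$. Let $\mathcal R$ be the set of Whitney cubes, possibly including $Q$, that contain a partner of a point of $Q$. Put $Y:=g(Q)\cup\bigcup_{R\in\mathcal R}g(R)$, and let $W\supset Y$ be an open set in which every loop in $Y$ is null-homotopic.

Then $g$ can be changed on $\Int Q$ to a generic map that sends $Q$ into $W$ and has no singular point in $Q$.
\end{lemma}

\begin{proof}
Choose disjoint PL arcs $J_R\subset\Int Q$, for $R\in\mathcal R$, such that the singular points on $J_R$ are exactly the points of $Q$ with a partner in $R$. For $R\neq Q$, choose a PL arc $J'_R\subset\Int R$ whose singular points are exactly those partners. Put $J'_Q:=\varnothing$. The sets $\Gamma_R:=g(J_R\cup J'_R)$ are disjoint connected graphs in $Y$, and $g^{-1}(\Gamma_R)=J_R\cup J'_R$.

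Each inclusion $\Gamma_R\subset W$ extends over the cone on $\Gamma_R$. Since $2+d<2d$, general position as in Lemma \ref{L:GP} makes these extensions disjoint PL embeddings. Their images $C_R\subset W$ can moreover be taken to satisfy $C_R\cap g(K)=\Gamma_R$.

Triangulate $K$ and a large cube in $\R^{2d}$ so that $g$ is simplicial and each $C_R$ is a full subcomplex. Let $\chi_R$ be the simplicial map to $[0,1]$ with $\chi_R^{-1}(0)=C_R$. For small $\eps>0$, put $B_R:=\chi_R^{-1}[0,\eps]$. This is a regular neighborhood of the collapsible polyhedron $C_R$, so it is a PL $2d$-ball \cite[Chapter 3]{RS}. The balls $B_R$ are disjoint and lie in $W$.

Likewise $g^{-1}(B_R)=(\chi_Rg)^{-1}[0,\eps]$ is a regular neighborhood of $J_R\cup J'_R$. It thus consists of a PL $d$-ball $D_R\subset\Int Q$ and, if $R\neq Q$, a PL $d$-ball $D'_R\subset\Int R$. The boundaries of these balls make up $g^{-1}(\partial B_R)$. For small $\eps$, the balls contain no singular points other than those on the arcs.

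If $Q\in\mathcal R$, identify $D_Q$ and $B_Q$ with the cones on their boundaries, and replace $g|_{D_Q}$ by the cone on the embedding $g|_{\partial D_Q}$. For $R\neq Q$, the maps $g|_{D_R}$ and $g|_{D'_R}$ are proper embeddings in $B_R$. They meet transversally, with intersection number $I(Q,R)=0$. Repeated use of the Whitney trick in $\Int B_R$ replaces $g|_{D_R}$ by an embedding with the same boundary values that misses $g(D'_R)$. No other part of $K$ maps into the balls $B_R$, so the resulting map is as required.
\end{proof}

\subsection{Treating all cells in boundedly many rounds}\label{S:Rounds}

Let $g$ be a generic map on a subcomplex $K$ with $U^{(j-1)}\subset K\subset U^{(j)}$, and let $\sigma$ be a $j$-cell, which need not lie in $K$. We will solve three kinds of problems at $\sigma$. Each asks for a PL map $u:\sigma\to\R^{2d}$ that agrees with $g$ on $\partial\sigma$. The map equal to $u$ on $\sigma$ and to $g$ on the other cells of $K$ must be generic and satisfy one of the following:
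\begin{itemize}
\item[(P1)] no further condition;
\item[(P2)] $I(\sigma,R)=0$ for every Whitney cube $R\neq\sigma$;
\item[(P3)] $\sigma$ contains no singular point.
\end{itemize}
We consider (P2) and (P3) only when $j=d$ and $K=U$.

\begin{lemma}\label{L:Rounds}
Fix a constant $s$, a dimension $j$, and one of the three problems. The $j$-cells can be partitioned into classes $\mathcal C_1,\dots,\mathcal C_N$, with $N$ a constant, so that the following holds for each $i$.

Suppose that $g:K\to\R^{2d}$ is generic, $2s$-controlled, and of finite type. Suppose also that at each $\sigma\in\mathcal C_i$, the problem has a solution with values in $V_s(\sigma)$. Then $g$ can be defined or redefined on the interiors of the cells of $\mathcal C_i$ so that it remains generic, $2s$-controlled, and of finite type, and so that the condition holds at every $\sigma\in\mathcal C_i$.
\end{lemma}

\begin{proof}
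Let $M$ be the constant given by Lemma \ref{L:Close} (a) for $t=2s$. By Lemma \ref{L:Close} (c), we can color the $j$-cells with a constant number of colors so that distinct $M$-close cells have different colors. The color classes are the $\mathcal C_i$.

Fix $k$ with $2^{-k}\sqrt{2d}<1/(2s)$. Let $O_\sigma$ be the interior of the union of the dyadic cubes of side $2^{-k}\ell_\sigma$ that meet $V_s(\sigma)$. Then
\[
V_s(\sigma)\subset O_\sigma\subset V_{2s}(\sigma),
\]
and $\beta_\sigma(O_\sigma)$ belongs to a fixed finite set.

Only cells $M$-close to $\sigma$ can meet $\sigma$ or have images meeting $O_\sigma$. So whether a map $u:\sigma\to O_\sigma$ is a solution depends only on $u$ and on the restrictions of $g$ to those cells. After applying $\alpha_\sigma$ and $\beta_\sigma$, these restrictions, together with $\sigma$ and $O_\sigma$, range over a fixed finite set, by Lemma \ref{L:Close} (c). For each member of this set that admits a solution, choose one solution once and for all. Transporting the chosen solutions back gives a map $u_\sigma:\sigma\to O_\sigma$ for each $\sigma\in\mathcal C_i$.

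Use all the maps $u_\sigma$ at once. The result is $2s$-controlled and of finite type. The sets $V_{2s}(\sigma)$ with $\sigma\in\mathcal C_i$ are disjoint, and each contains both the old and the new image of its cell. So the modifications do not affect one another.
\end{proof}

By a \textbf{pass with parameter $s$}, we mean the successive application of Lemma \ref{L:Rounds} to $\mathcal C_1,\dots,\mathcal C_N$. Since $N$ is a constant, a pass preserves finite type. However, $N$ depends on $s$. We must therefore choose $s$ before the pass begins, and check that solutions with values in $V_s(\sigma)$ exist regardless of the choices made in earlier rounds. During a pass, only finitely many cells have images meeting $V_s(\sigma)$, so Lemmas \ref{L:GP} and \ref{L:Trick} can be applied to their union.

\subsection{The extension theorem}\label{S:Proof}

\begin{theorem}\label{T:Extension}
For every $d\geq3$ and $L\geq1$, there is an $L'=L'(d,L)$ such that every $L$-bi-Lipschitz map $f$ from a set $A\subset\R^d$ to $\R^{2d}$ extends to an $L'$-bi-Lipschitz map $\R^d\to\R^{2d}$.
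\end{theorem}

\begin{proof}
The map $f$ extends to the closure of $A$ with the same constant, so we may assume that $A$ is closed, nonempty, and proper. By Lemma \ref{L:Criterion}, it suffices to construct an injective map $U\to\R^{2d}$ of finite type that is $t$-controlled for a constant $t$.

\smallskip
\textbf{Step 1: a generic extension.}
We construct a generic, controlled map of finite type on $U^{(j)}$ by induction on $j$, starting from the empty map on $U^{(-1)}$. Suppose that $g$ is such a map on $U^{(j-1)}$ and is $t$-controlled. By Lemma \ref{L:Close} (a) and (b), there is a constant $t'\geq t$ with $g(\partial\sigma)\subset V_{t'}(\sigma)$ for every $j$-cell $\sigma$.

Since $j-1\leq d-1$, Corollary \ref{C:Regions} (a) gives a constant $s\geq t'$ such that $g|_{\partial\sigma}$ extends to a map $\sigma\to V_s(\sigma)$. (For $j=0$, this says that $V_s(\sigma)$ is nonempty.) Whichever other $j$-cells have been treated, Lemma \ref{L:GP} perturbs this extension to a solution of (P1) in $V_s(\sigma)$. A pass with parameter $s$ completes the induction step.

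For $j=d$, we obtain a generic, $t_1$-controlled map $g_1:U\to\R^{2d}$ of finite type, where $t_1$ is a constant. We will not change it again on $U^{(d-1)}$. Put $Z:=g_1(U^{(d-1)})$.

\smallskip
\textbf{Step 2: canceling the intersection numbers.}
By Lemma \ref{L:Close} (a), there is a constant $M_1$ such that Whitney cubes whose images under $g_1$ meet are $M_1$-close. Corollary \ref{C:Regions} (b) gives a constant $t_2\geq t_1$ and spheres $\Sigma_{Q,R}$ in $V_{t_2}(Q)-Z$ for all $M_1$-close pairs. By Corollary \ref{C:Regions} (a), there is a constant $s\geq t_2$ such that any two points of $V_{t_2}(Q)$ are joined by a path in $V_s(Q)$.

We make a pass for (P2) with parameter $s$, starting from $g_1$. Let $g$ be the current map when the class of $Q$ is reached. It agrees with $g_1$ on $Q$ and on all untreated cubes. If $R$ has been treated, then $I(Q,R)=0$, because this held after $R$ was treated and neither cube has been changed since. Hence the cubes $R$ with $I(Q,R)\neq0$ are untreated and are $M_1$-close to $Q$.

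Choose a small $d$-cube $Q_0\subset\Int Q$ containing no singular point. For each $R$ with $I(Q,R)\neq0$, join $g(Q_0)$ to $\Sigma_{Q,R}$ by a path in $V_s(Q)$. By general position, these paths can avoid the $(d-1)$-dimensional polyhedron $Z\cap V_s(Q)$. Given integers $m_R$, we can then add multiples of the spheres to $g|_{Q_0}$ along the paths. This gives a map $u:Q_0\to V_s(Q)-Z$, equal to $g$ on $\partial Q_0$, such that the cycle $u-g|_{Q_0}$ is homologous in $V_s(Q)-Z$ to $\sum_Rm_R\Sigma_{Q,R}$.

By Lemma \ref{L:GP}, a small perturbation of $u$ makes the map obtained by using $u$ on $Q_0$ generic. For any Whitney cube $P\neq Q$, this modification changes $I(Q,P)$ by the intersection number of the cycle $u-g|_{Q_0}$ with $g|_P$. That number is
\[
\pm\sum_Rm_R\,\lk(\Sigma_{Q,R},g_1|_{\partial P}),
\]
which equals $\pm m_P$ if $P$ is one of the cubes $R$ and is zero otherwise. In particular, it does not depend on how $g$ has been changed in the interior of $P$. Taking $m_R=\pm I(Q,R)$, with suitable signs, solves (P2) in $V_s(Q)$.

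The pass yields a generic, $t_3$-controlled map $g_2$ of finite type, where $t_3:=2s$. All its intersection numbers vanish, since that of each pair is made zero when the later of its two cubes is treated.

\smallskip
\textbf{Step 3: removing the double points.}
By Lemma \ref{L:Close} (a) and (b), there is a constant $t_4\geq t_3$ such that $g_2(R)\subset V_{t_4}(Q)$ whenever $g_2(R)$ meets $g_2(Q)$. By Corollary \ref{C:Regions} (a), there is a constant $s'\geq t_4$ such that every loop in $V_{t_4}(Q)$ is null-homotopic in $V_{s'}(Q)$.

We make a pass for (P3) with parameter $s'$, starting from $g_2$. Treating a cube leaves it with no singular point, so it creates no singular points in other cubes. Thus, when the class of $Q$ is reached, every partner of a point of $Q$ lies in an untreated cube. On those cubes and on $Q$, the current map is still $g_2$.

It follows that $I(Q,R)=0$ for all $R\neq Q$, and that the set $Y$ in Lemma \ref{L:Trick} lies in $V_{t_4}(Q)$. That lemma, with $W=V_{s'}(Q)$, solves (P3). At the end of the pass, we have an injective, $2s'$-controlled map $U\to\R^{2d}$ of finite type, as required.
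\end{proof}

\section{The exceptional pair and the classification}\label{S:Classification}

We prove Theorem \ref{T:B} in Section \ref{S:Wild} and Theorem \ref{T:C} in Section \ref{S:All}, where we also give applications. Section \ref{S:Questions} lists some problems that remain.

\subsection{A wild disk in $\R^4$}\label{S:Wild}

For $d=2$, the simple connectivity in Lemma \ref{L:Duality} (a) fails. To see this, we use the arc of Fox and Artin \cite[Example 1.1]{FA}, whose complement in $S^3$ is not simply connected. That arc consists of two endpoints together with a doubly infinite stack of copies of one polygonal tangle, converging to those endpoints. Removing the endpoints from $S^3$ thus turns the rest of the arc into a properly embedded line in $S^2\times\R$ that is invariant under a translation of $\R$.

\begin{theorem}\label{T:Wild}
There is a set $A\subset\R^2$, the disjoint union of a closed disk and a circle, and a bi-Lipschitz map $f:A\to\R^4$ that has no continuous injective extension $\R^2\to\R^4$.
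\end{theorem}

\begin{proof}
Round the corners of the Fox--Artin line periodically. Identify $S^2\times\R$ with $\R^3-\{0\}$ so that the translation becomes multiplication by $2$. We obtain an injective continuous map $\gamma:[0,\infty)\to\R^3$ that is a smooth immersion on $(0,\infty)$ and satisfies $\gamma(2r)=2\gamma(r)$. The complement of its image is not simply connected.

The ratio $|\gamma(r)-\gamma(r')|/|r-r'|$ is unchanged when $r$ and $r'$ are doubled. It extends to a positive continuous function on the compact set $\{1\leq r\leq2,\ 0\leq r'\leq r\}$. Hence $\gamma$ is bi-Lipschitz. So is the map
\[
h(r,v):=(\gamma(r),v)\in\R^3\times\R
\]
on the half-plane $H:=[0,\infty)\times\R$. The complement of $h(H)$ is $(\R^3-\gamma[0,\infty))\times\R$, which is not simply connected.

To make the domain compact, translate the source and target so that $0\notin H$ and $0\notin h(H)$. Then $|h(x)|/|x|$ is bounded above and below on $H$. The inversion $\iota(x):=x/|x|^2$ satisfies $|\iota(x)-\iota(y)|=|x-y|/(|x||y|)$, so $\iota\circ h\circ\iota$ is bi-Lipschitz on $\iota(H)$. It extends to a bi-Lipschitz map $h'$ on the closed round disk $D:=\iota(H)\cup\{0\}$. The space $\R^4-h'(D)$ is homeomorphic to $\R^4-h(H)$ with one point removed, so it is not simply connected either.

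Let $\Delta\subset\R^2$ be a closed disk disjoint from $D$, and put $A:=D\cup\partial\Delta$. Let $f$ equal $h'$ on $D$, and let it map $\partial\Delta$ by a smooth embedding to an essential loop in $\R^4-h'(D)$. This map is bi-Lipschitz, because it is so on each of two disjoint compact sets with disjoint images. A continuous injective extension would restrict on $\Delta$ to a null-homotopy of that loop in $\R^4-h'(D)$.
\end{proof}

\begin{remark}\label{R:Finite}
A map with $L'$-bi-Lipschitz extensions from all finite subsets of its domain has an $L'$-bi-Lipschitz extension, by the Arzel\`a--Ascoli theorem. So the extension property can be tested on finite sets. In particular, there is an $L$ for which $L$-bi-Lipschitz maps from finite subsets of $\R^2$ to $\R^4$ require extensions with arbitrarily large constants.
\end{remark}

\subsection{All pairs of dimensions, and applications}\label{S:All}

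\begin{theorem}\label{T:Classification}
For positive integers $d$ and $n$, the following are equivalent:
\begin{itemize}
\item[(a)] The pair $(d,n)$ has the extension property.
\item[(b)] Every bi-Lipschitz map from a compact subset of $\R^d$ to $\R^n$ has a continuous injective extension $\R^d\to\R^n$.
\item[(c)] $n\geq2d$ and $(d,n)\neq(2,4)$.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (a) implies (b). Assume (b). Invariance of domain gives $n\geq d$, and Theorem \ref{T:Wild} gives $(d,n)\neq(2,4)$. The range $d\leq n\leq2d-1$ is excluded by the familiar linking argument. Indeed, $0\leq n-d\leq d-1$ in this range, so $\R^d$ contains a closed $d$-ball $B$ and a round $(n-d)$-sphere $S$ disjoint from it. Map $\partial B\cup S$ to a pair of round spheres in $\R^n$ with linking number $\pm1$. An injective extension over $B$ would force this linking number to vanish. Thus (c) holds.

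Finally, assume (c). For $n\geq2d+1$, (a) is the theorem of David and Semmes \cite[Section 17]{DS}, together with Remark \ref{R:Finite}. For $(d,n)=(1,2)$, it follows from the theorem of MacManus \cite{Mac}. The remaining cases are given by Theorem \ref{T:Extension}.
\end{proof}

Part (c) of the next result was proven by David and Semmes \cite{DS} with $\R^{2d+1}$ in place of $\R^{2d}$ as the target of $F$. We use uniform rectifiability in their sense.

\begin{corollary}
Let $d\geq3$.
\begin{itemize}
\item[(a)] A subset of $\R^{2d}$ lies in a bi-Lipschitz image of $\R^d$ in $\R^{2d}$ if and only if it admits a bi-Lipschitz embedding into $\R^d$.
\item[(b)] Every quasi-isometric embedding $\R^d\to\R^{2d}$ is at bounded distance from a bi-Lipschitz embedding.
\item[(c)] Let $E\subset\R^{2d}$ be a $d$-dimensional uniformly rectifiable set. For each $\eps>0$, there is an $M$ such that for all $x\in E$ and $r>0$, some $M$-bi-Lipschitz map $F:\R^d\to\R^{2d}$ satisfies
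\[
\mathcal H^d\bigl((E\cap B(x,r))-F(\R^d)\bigr)\leq\eps r^d.
\]
\end{itemize}
\end{corollary}

\begin{proof}
In (a), one implication is clear, and the other follows by applying Theorem \ref{T:Extension} to the inverse of the embedding. In (b), the given map is bi-Lipschitz on $k\Z^d$ for large $k$. Any bi-Lipschitz extension of this restriction is at bounded distance from the given map. For (c), take the map $F_0:\R^d\to\R^{2d+1}$ provided by \cite{DS}, and apply Theorem \ref{T:Extension} to its restriction to $F_0^{-1}(E)$.
\end{proof}

\subsection{Possible extensions and questions}\label{S:Questions}

Neither Proposition \ref{P:Uniform} nor Lemma \ref{L:Rounds} gives a useful numerical bound. When double points must be removed rather than avoided, the true growth of the constant is not clear.

\begin{question}
Can $L'(d,L)$ in Theorem \ref{T:A} be taken to be polynomial in $L$, for each fixed $d$?
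\end{question}

The obstruction in Theorem \ref{T:B} is the fundamental group of the complement. The proof of Theorem \ref{T:A} also uses the Whitney trick, which is unavailable in dimension $4$ even when the complement is simply connected.

\begin{question}
For which sets $A\subset\R^2$ does every bi-Lipschitz map $A\to\R^4$ extend to a bi-Lipschitz embedding of $\R^2$? Does such an extension always exist when the image of $A$ lies in a hyperplane?
\end{question}

\end{document}
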